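\documentclass[12pt,reqno]{amsart}
\usepackage[margin=.9in,a4paper]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\check R}
\newcommand{\uq}{\mathrm U_q(\mathcal L(\mathfrak g))}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Lim}{Lim}

\title{Reduced qKZ equation: a proof for the ground states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the reduced quantum Knizhnik--Zamolodchikov equation for the zero temperature density operators of antiferromagnetic chains associated with quantum loop algebras, without assumptions on the spectrum of transfer operators or on limits. For every simple Lie algebra the result covers Kirillov--Reshetikhin modules from an explicit list, in the whole range $0<q\le1$. For the vector representation of $\mathfrak{sp}_{2l}$ the same statement is false. As an application we show that the spin $1/2$ Heisenberg antiferromagnet has only one translation invariant ground state.
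\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the reduced quantum Knizhnik--Zamolodchikov (qKZ) equation for the correlation functions of the spin chains associated with a quantum loop algebra $\uq$. We prove it directly for the ground states of the infinite chain.

For $\mathfrak{sl}_2$ the equation goes back to the vertex operator approach \cite{JMMN,JM}. The resulting formulas for the spin $1/2$ chain were rederived by the Bethe ansatz in \cite{KMT}, and the condensation of Bethe roots needed there was proved in \cite{Koz}. Examples of higher rank were studied in \cite{BHN,RK,Rib20}. Kl\"umper, Nirov and Razumov \cite{KNR}, extending the method of \cite{AK}, obtained the equation for an arbitrary quantum loop algebra, and Razumov \cite{Raz} related it to the ordinary qKZ equation.

The argument of \cite{KNR} yields identities at finite Trotter number in which one spectral parameter is tied to the temperature. It uses assumptions on the leading eigenvectors of the vertical transfer operators. To get a difference equation one must also grant that a zero temperature limit exists, does not depend on how it is taken, and can be continued analytically. We know of no proof of the equation for a Lie algebra of rank greater than one.

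We obtain the following results. Throughout, ground states are translation invariant, and the twist parameters of \cite{KNR} are zero.

\begin{enumerate}
\item Unitarity and crossing imply that the energy per site is at least the value predicted by the inversion relation. For every state attaining this value, the inhomogeneous density operators continue analytically and satisfy the reduced qKZ equation (theorem \ref{t:main}).
\item For $0<q<1$ the bound is attained if and only if the crystal of the module satisfies a finite condition independent of $q$. The ground states then correspond bijectively to those of the crystal (theorem \ref{t:crystal}).
\item The bound is attained for all $0<q\le1$ for all perfect Kirillov--Reshetikhin modules of types $A$, $B$, $D$, and for a fundamental module of each remaining type. Hence the equation holds unconditionally for these chains (theorem \ref{t:list}).
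\item The ground state is unique, so that the zero temperature limit exists, for the vector representation of $\mathfrak{sl}_{l+1}$ with $0<q<1$ and for the spin $1/2$ Heisenberg antiferromagnet (theorem \ref{t:unique}).
\item Some condition on the module is necessary. For the vector representation of $\mathfrak{sp}_{2l}$, $l\ge2$, the conclusion of theorem \ref{t:main} fails (theorem \ref{t:sp}).
\end{enumerate}

The ground states of the spin $1/2$ chain are surveyed by Ryan \cite{Rya}. According to that paper, they have been classified in the massive antiferromagnetic range only for large anisotropy, and uniqueness in the critical range is known only at the free fermion point. The last result above agrees with the loss of analyticity found from numerical data in \cite{RKP,Rib22}.

Several ingredients are borrowed. Our normalization is that of the inversion relation method \cite{Bax}. Estimates in the physical strip based on unitarity and crossing are familiar from factorized scattering, see \cite{Lec}. The locality lemma combines the boost operator \cite{Tha} with a Lieb--Robinson estimate; for quasilocality in the Hilbert--Schmidt norm see \cite{IMPZ}. We also use the spectral flow \cite{BMNS} and perfect crystals \cite{KMN}. The cancellation of poles in section \ref{ss:unique} is in the spirit of \cite{BJMST}.

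Section \ref{s:R} describes the $R$-operators and their normalization. In section \ref{s:D} we bound the Hamiltonian from below and define the density operator. The reduced qKZ equation is proved in section \ref{s:qkz}, and in section \ref{s:G} we find chains to which it applies. The locality lemma is proved in the appendix.

\section{Quantum loop algebras and $R$-operators}\label{s:R}

\subsection{Unitarity and crossing relations}

Let $V$ be a Hilbert space of finite dimension $d>1$ and $P$ the permutation operator on $V\otimes V$. We write $\cR=PR$, denote the adjoint by $\dagger$, and reserve the asterisk for duals. Let $\Sigma$ be the strip $0\le\re u\le1$. We call a meromorphic function $R\colon\mathbb C\to\End(V\otimes V)$ \emph{admissible} if it has two properties.

\begin{itemize}
\item[(A1)] $R(0)=P$, and
\begin{equation}\label{ybe}
\cR_{01}(v)\cR_{12}(u)\cR_{01}(u-v)=\cR_{12}(u-v)\cR_{01}(u)\cR_{12}(v).
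\end{equation}
\item[(A2)] $R$ is holomorphic and bounded on $\Sigma$. The operator $R(u)$ is unitary for $\re u=0$, and its partial transpose $R(u)^{t_1}$ is unitary for $\re u=1$.
\end{itemize}

As in \cite{KNR}, the $R$-operator on $V^*\otimes V$ is $R^*(u)=(R(u)^{-1})^{t_1}$. Since $R(u)^\dagger=R(-\bar u)^{-1}$, we have
\begin{equation}\label{dual}
R^*(u)=\big(R(u+2)^{t_1}\big)^\dagger,\qquad \re u=-1,
\end{equation}
and this operator is unitary. We call $R$ \emph{self-dual} if $R^*(u)$ is proportional to $\sigma_1R(u+1)\sigma_1^{-1}$ for a fixed unitary $\sigma\colon V\to V^*$.

\subsection{Kirillov--Reshetikhin modules}

We use the generators and the Hopf structure of $\uq$ given in \cite{KNR}, with $0<q<1$ and $(\alpha_i|\alpha_i)=2d_i$. Put $r=(\theta|\theta)/2$ and $s=rh^\vee$, where $\theta$ is the highest root and $h^\vee$ the dual Coxeter number.

Let $V=V^{(i)}_n$ be the Kirillov--Reshetikhin module of highest weight $\mu=n\varpi_i$, where $n=1$ if $\mathfrak g$ is exceptional. Denote by $v_\pm$ its highest and lowest weight vectors. Let $R^0(z)$ be the $R$-operator in the homogeneous gradation which fixes $v_+\otimes v_+$. We need the following facts \cite{KMN,Kas,Nak,OkS,Cha,OhS}.

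\begin{itemize}
\item[(K1)] After a shift of the spectral parameter, $V$ has a scalar product for which the $q^{h_j}$ are Hermitian and $e_j^\dagger=f_jq_j^{h_j}$.
\item[(K2)] $R^0$ is rational and satisfies the Yang--Baxter equation. Since $V\otimes V$ is simple, $R^0(1)=P$. With the proper choice between $z$ and $z^{-1}$, the zeros of the monic denominator $p(z)$ of $R^0$ have moduli $q^{m_1},q^{m_2},\ldots$ with all $m_a>0$. Likewise, the poles of the normalized $R$-operator on $V^*\otimes V$ lie on one side of the circle where it is unitary, and those of its inverse on the other side. Denominators are taken for generic $q$.
\item[(K3)] $V$ has a crystal pseudobase with crystal $\cB$. In a suitable orthonormal weight basis, $\cR^0(z)$ is smooth in $(q,z)\in[0,1)\times\{|z|=1\}$. At $q=0$ it is the diagonal operator $z^H$, where $H\le0$ is the energy function on $\cB\otimes\cB$ vanishing at $v_+\otimes v_+$.
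\end{itemize}

Positivity in (K1) is usually stated for small $q$. The module has the same character for all $q\in(0,1)$ \cite{Her}, so its specializations stay simple. Hence the form stays nondegenerate, and therefore positive. Property (K1) is inherited by tensor products, so $R^0(z)$ is unitary for $|z|=1$ by Schur's lemma. In particular, on this circle it has no poles in $q$, which gives the smoothness in (K3).

\subsection{Normalization}\label{ss:norm}

We pass to the gradation $s_j=d_j$, for which the quantities $X_V$ and $\lambda$ of \cite{KNR} are $1$ and $2$, and put $\zeta=q^{-u}$. The $R$-operator becomes $g_1^uR^0(z)g_1^{-u}$, where $g=q^x$ for a fixed real Cartan element $x$ and $z=q^{\pm su}$.

On the dual module $V^*_\zeta$ the operators $e_j^\dagger$ and $f_jq_j^{h_j}$ are $-\bar\zeta^{d_j}f_j^t$ and $-(q^2/\zeta)^{d_j}f_j^t$. Thus $V^*_\zeta$ has property (K1) for $|\zeta|=q$. By Schur's lemma, the $R$-operator on $V^*\otimes V$ is proportional to a unitary one for $\re u=-1$. As in \eqref{dual}, the same is then true of $(g_1^uR^0(z)g_1^{-u})^{t_1}$ for $\re u=1$.

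The last operator has the eigenvector $v_-^*\otimes v_+$, with the eigenvalue
\[
c(z)=\langle v_-\otimes v_+,\,R^0(z)\,v_-\otimes v_+\rangle .
\]
It also has a matrix entry equal to $1$, so $|c|\ge1$ for $\re u=1$. On the other hand, $c(1)=0$, and the maximum principle gives $|c(z)|<1$ for $1<|z|\le\infty$. Therefore $z=q^{su}$. The operators $R^0(0)$ and $R^0(\infty)$ are the two triangular $R$-matrices of $\mathrm U_q(\mathfrak g)$, whence
\[
|c(\infty)|=|c(0)|^{-1}=q^{\kappa},\qquad \kappa=(\mu\,|\,\mu-w_0\mu).
\]
The zeros of the polynomial $pc$ are the poles of $(R^0)^{t_1}/c$, and $z=1$ is one of them. By (K2), they all lie in $|z|>q^s$.

Solving the Dirichlet problem in the annulus $q^s\le|z|\le1$, we find a function $\rho(u)$, holomorphic and without zeros on $\Sigma$, such that $|\rho p|=1$ for $\re u=0$, $|\rho pc|=1$ for $\re u=1$, and $\rho(0)p(1)=1$. It continues meromorphically by reflection. The operator
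\begin{equation}\label{norm}
R(u)=\rho(u)\,p(z)\,g_1^uR^0(z)g_1^{-u},\qquad z=q^{su},
\end{equation}
is admissible. By Jensen's formula, the mean of $\log|\rho|$ is $0$ on the outer circle and $-\log|p(0)c(0)|$ on the inner one. Hence the mean of $z\partial_z\log(\rho p)$ over $|z|=1$ is
\begin{equation}\label{nu}
\nu=\deg p-\frac1s\Big(\sum_am_a-\kappa\Big).
\end{equation}

\section{Density operator}\label{s:D}

In this section and the next one, $R$ is any admissible $R$-operator.

\subsection{Hamiltonian}

Let $\cA$ be the $C^*$-algebra of the chain with a copy of $V$ at each site of $\mathbb Z$. Let $\cA_I$ be the subalgebra of a set $I$ of sites, and $\tau$ the shift to the right. The Hamiltonian is $\sum_j\tau^j(h)$, where $h=-\cR_{01}'(0)$. By a \emph{ground state} we mean a translation invariant state $\omega$ minimizing $\omega(h)$. These are exactly the translation invariant ground states in the algebraic sense \cite{BR}.

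Define
\[
M_N(u)=R_{0N}(u)\cdots R_{01}(u),\qquad W_N(u)=\cR_{N-1,N}(u)\cdots\cR_{01}(u)=C_NM_N(u),
\]
where the cyclic permutation $C_N$ moves the factor $0$ to the place $N$. For $\re u=0$ these operators are unitary. For $\re u=1$ the operator $M_N^{t_0}=R_{01}^{t_0}\cdots R_{0N}^{t_0}$ is unitary. Then each of the $d^2$ blocks of $M_N$ has norm at most $1$, and $\|M_N\|\le d$. The three lines theorem gives a bound independent of $N$,
\begin{equation}\label{bound}
\|W_N(u)\|\le d^{\,\re u},\qquad u\in\Sigma .
\end{equation}
For imaginary $u$ the operator $W_N'W_N^{-1}$ is Hermitian. Expanding $W_N(u+x)W_N(u)^{-1}$ to first order in $x>0$, we obtain from \eqref{bound}
\begin{equation}\label{lower}
W_N'(u)W_N(u)^{-1}\le\log d .
\end{equation}
At $u=0$ this reads $\sum_{j=0}^{N-1}\tau^j(h)\ge-\log d$. So $\omega(h)\ge0$ for every translation invariant state. We call $R$ \emph{saturated} if its ground states have $\omega(h)=0$.

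For example, if $d=2$ and $R(u)$ is the admissible multiple
\[
\frac{\Gamma(1-u/2)\,\Gamma(1/2+u/2)}{\Gamma(1+u/2)\,\Gamma(1/2-u/2)}\,\frac{P-u}{1-u}
\]
of $P-u$, then $h=P-1+2\log2$, and the bound is Hulth\'en's energy.

\subsection{Inhomogeneous density operator}

The next lemma is proved in the appendix. It uses only (A1) and unitarity on the imaginary axis.

\begin{lemma}\label{l:loc}
For local $Z$ and imaginary $u$, the sequence $W_N(u)ZW_N(u)^{-1}$ converges in norm, with error at most $Ce^{-aN}\|Z\|$. The constants $C,a>0$ depend only on $d$, the support of $Z$, a bound $T\ge|u|$, and a bound for $\|R'\|$ on $[-iT,iT]$.
\end{lemma}

Denote the limit by $\gamma(u)(Z)$. For local $Z$ the operator $W_N^{-1}ZW_N$ is independent of large $N$, so $\gamma(u)$ is an automorphism of $\cA$. Put $\gamma_k(u)=\tau^k\gamma(u)\tau^{-k}$. For a translation invariant state $\omega$ and imaginary $u_0,\ldots,u_m$, we define the density operator as the functional
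\begin{equation}\label{D}
D(u_0,\ldots,u_m)[Z]=\omega\big(\gamma_0(u_0)\cdots\gamma_m(u_m)(Z)\big),\qquad Z\in\cA_{[0,m]} .
\end{equation}
It is a state, continuous in the $u_j$, and $D(0,\ldots,0)$ is the restriction of $\omega$. If $Z$ is trivial at the site $m$, the last argument can be dropped. Repeated use of \eqref{ybe} gives
\[
W_N(v)\,\tau(W_N(u))\,\cR_{01}(u-v)=\cR_{N,N+1}(u-v)\,W_N(u)\,\tau(W_N(v)),
\]
and in the limit we obtain the exchange relation
\begin{equation}\label{exch}
D(\ldots,u_k,u_{k+1},\ldots)[Z]=D(\ldots,u_{k+1},u_k,\ldots)[\cR Z\cR^{-1}],\qquad \cR=\cR_{k,k+1}(u_k-u_{k+1}).
\end{equation}

We also need the function
\[
\varepsilon(u)=-D(u,0)[R(u)^{-1}R'(u)] .
\]
Since $W_N'W_N^{-1}=\sum_{j=0}^{N-1}\tau^j(W_{N-j}R_{01}^{-1}R_{01}'W_{N-j}^{-1})$, the lemma and \eqref{lower} give, for imaginary $u$,
\begin{equation}\label{eps}
\varepsilon(u)=-\lim_{N\to\infty}N^{-1}\omega(W_N'W_N^{-1})\ge0,\qquad \varepsilon(0)=\omega(h).
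\end{equation}

\subsection{Zero temperature limit}\label{ss:zero}

Let us compare \eqref{D} with the definition in \cite{KNR}. There one inserts adjacent sites with the parameters $u_j$ into a homogeneous ring. After the Trotter limit, the density operator is the restriction to these sites of a Gibbs state. Its Hamiltonian is, up to a constant factor, the logarithmic derivative of the inhomogeneous transfer operator. It differs from the homogeneous Hamiltonian by bounded terms near the inserted sites.

By the Yang--Baxter equation, conjugation by $\cR_{k,k+1}(u_j)$ moves the inserted site from $k$ to $k+1$. Therefore the expectation of $Z$ equals the expectation of its conjugate by $W_N(u_0)\,\tau(W_N(u_1))\cdots\tau^m(W_N(u_m))$ in the chain whose inserted sites are $N,\ldots,N+m$. Now let the length of the ring, and then $N$, tend to infinity. The equilibrium state $\omega_\beta$ of the infinite chain is unique \cite{Ara}, so lemma \ref{l:loc} gives \eqref{D} with $\omega=\omega_\beta$.

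Every limit point of $\omega_\beta$ as $\beta\to\infty$ is a ground state. Hence every zero temperature limit point of the density operators of \cite{KNR} has the form \eqref{D} with a ground state $\omega$.

\section{Reduced qKZ equation}\label{s:qkz}

Fix imaginary $v=(v_1,\ldots,v_m)$ and put
\[
L(u)=R_{0m}(u-v_m)\cdots R_{01}(u-v_1),\qquad L^*(u)=R^*_{0m}(u-v_m)\cdots R^*_{01}(u-v_1),
\]
so that $L^*=(L^{-1})^{t_0}$. Below, $X$ acts at the site $0$ and $Y$ at the sites $1,\ldots,m$. The equations to be proved are
\begin{align}
D^*(u,v)[X^tY]&=D(u,v)[X\,L(u)^{-1}Y\,L(u)],\label{first}\\
D(u+2,v)[XY]&=D^*(u,v)[X^tL^*(u)^{-1}Y\,L^*(u)],\label{second}
\end{align}
where $D^*$ is a functional on $\End(V^*\otimes V^{\otimes m})$. These are the first and the second equations of \cite{KNR}, written for the first site instead of the last one. The two forms are related by the reflection of the chain, which replaces $R$ by the admissible operator $PRP$ and $u$ by $-u$.

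Until section \ref{ss:full}, $\omega$ is an ergodic translation invariant state with $\omega(h)=0$. We work in its GNS representation, with cyclic vector $\Omega$ and with the unitary $U$ which fixes $\Omega$ and implements $\tau$. The weak closure of $\cA_I$ is denoted by $\cM_I$, and the Ces\`aro limit over $N$ by $\Lim$. Ergodicity implies that $\Lim\tau^{-N}(Z)=\omega(Z)$ strongly, and that only scalars commute with both $\cA$ and $U$ \cite{BR}.

\subsection{Analytic continuation}

Consider the operator
\[
K(u)=U^{-1}\cR_{01}(u),\qquad K(u)^N=U^{-N}W_N(u).
\]
By \eqref{bound} its powers are bounded by $d$ on $\Sigma$. By the mean ergodic theorem, the strong limit $\Pi(u)=\Lim K(u)^N$ exists for every $u\in\Sigma$. It is an idempotent onto the fixed vectors of $K$, and $K\Pi=\Pi K=\Pi$. Similarly, $\Pi^\dagger$ is an idempotent onto the fixed vectors of $K^\dagger$.

The function $\Pi$ is holomorphic inside $\Sigma$. By dominated convergence it is the Poisson integral of its values on the boundary. Thus $\Pi$ and $\Pi^\dagger$, applied to any vector, have these values as nontangential limits almost everywhere.

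We first show that $\Pi$ is not zero. The harmonic function $f_N(u)=\re\big(1-d^{-u}\omega(W_N(u))\big)$ is nonnegative on $\Sigma$ and vanishes at $0$. Its normal derivative at $0$ is $\log d+N\omega(h)=\log d$. For $0<y<x\le1/2$, Harnack's inequality in the disc $|u-x|<x$ gives $f_N(y)\ge yf_N(x)/(2x-y)$. Letting $y\to0$, we find
\[
f_N(x)\le2x\log d
\]
for all $N$. Hence $\langle\Omega,\Pi(x)\Omega\rangle\ne0$ for small $x>0$. This is the only place where the condition $\omega(h)=0$ is used.

Next let $u$ be imaginary, so that $K$ is unitary. By lemma \ref{l:loc}, $K^NZK^{-N}-\tau^{-N}(\gamma(u)(Z))$ tends to zero. Multiplying by $\Pi$ on both sides and averaging, we obtain
\begin{equation}\label{PZP}
\Pi(u)Z\,\Pi(u)=\omega(\gamma(u)(Z))\,\Pi(u),\qquad Z\in\cA .
\end{equation}
Suppose that $\xi,\xi'$ are orthonormal fixed vectors. By \eqref{PZP}, the map $Z\xi\mapsto Z\xi'$ defines a partial isometry commuting with $\cA$. It commutes with $K$, because $K$ normalizes $\cA$, and hence with $U$. So it is a scalar, which is absurd. Thus $\Pi$ has rank at most one on the imaginary axis.

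The $2\times2$ minors of $\Pi$ are bounded holomorphic functions, so they vanish inside $\Sigma$ and almost everywhere on $\re u=1$. The rank of a norm continuous family of idempotents is constant, and $\langle\Omega,\Pi\Omega\rangle\neq0$ almost everywhere on the boundary. Therefore $\Pi$ has rank one inside $\Sigma$ and at almost every boundary point.

Consequently, the function
\[
F(u)[Z]=\tr(\Pi(u)Z)
\]
is holomorphic inside $\Sigma$ and bounded by $d\|Z\|$. The identity $F[Z]\langle\Omega,\Pi\Omega\rangle=\langle\Pi^\dagger\Omega,Z\Pi\Omega\rangle$ shows that its boundary values are given almost everywhere by the same formula. By \eqref{PZP}, the expression $F(u)[\gamma_1(v_1)\cdots\gamma_m(v_m)(Z)]$ continues $D(u,v)[Z]$ to $0<\re u<1$. Its values on the imaginary axis are continuous, so the reflection
\begin{equation}\label{refl}
D(u,v)[Z]=\overline{D(-\bar u,v)[Z^\dagger]}
\end{equation}
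extends it to $|\re u|<1$.

Finally, differentiating $K\Pi=\Pi$, we get $\Pi K'\Pi=0$. Since $R_{01}^{-1}R_{01}'=K^{-1}K'$, it follows that
\begin{equation}\label{epszero}
\varepsilon(u)=0\quad\text{for all } u .
\end{equation}

\subsection{Half-line operators}

Call $u\in\Sigma$ \emph{regular} if $R(u)$ is invertible and $\Pi(u)$ has rank one. Almost all points of both boundary lines are regular. At a regular point write $\Pi=\xi\langle\eta,\cdot\,\rangle$, where $\langle\eta,\xi\rangle=1$.

Let $A,A',B,B'$ be local. For large $N$ we have $AW_N=W_N\tilde A$ and $W_N\tau^N(B')=\tau^N(\hat B')W_N$, with local $\tilde A$ and $\hat B'$ independent of $N$. Hence
\[
\omega\big(A\,\tau^N(B)\,W_NA'\tau^N(B')\big)=\langle\Omega,B\hat B'K^N\tilde AA'\Omega\rangle ,
\]
and the Ces\`aro limit is $\langle\Omega,B\hat B'\xi\rangle\langle\eta,\tilde AA'\Omega\rangle$.

Choose local $A_0,B_0$ with $\langle\eta,A_0\Omega\rangle=\langle\Omega,B_0\xi\rangle=1$. In view of \eqref{bound}, the weak limits
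\[
\phi=\Lim\tau^N(B_0)W_N\in\cM_{[0,\infty)},\qquad \psi=\Lim\tau^{-N}(W_NA_0)\in\cM_{(-\infty,0]}
\]
exist. They satisfy $\phi^\dagger\Omega=\eta$, $\psi\Omega=\xi$, and
\begin{gather}
\Lim\omega\big(A\,\tau^N(B)\,W_NA'\tau^N(B')\big)=\omega(A\phi A')\,\omega(B\psi B'),\label{fact}\\
\phi=\tau(\phi)\,\cR_{01}(u).\label{rec}
\end{gather}

Any solution $\phi'\in\cM_{[0,\infty)}$ of \eqref{rec} is a multiple of $\phi$. Indeed, $\phi'=U\phi'K$, so $\phi'^\dagger\Omega$ is fixed by $K^\dagger$ and is a multiple of $\eta$. Moreover, $\phi'=\tau^N(\phi')W_N$ gives $A\phi'=\phi'\tilde A$, so the vector $\phi'^\dagger\Omega$ determines all $\omega(A\phi'A')$.

For regular imaginary $w$, the relation $A\phi=\phi\tilde A$ means that $\gamma(w)(Z)\,\phi(w)=\phi(w)Z$. Then $\phi^\dagger\phi$ and $\phi\phi^\dagger$ commute with $\cA$, and by \eqref{rec} with $U$. Thus $\phi(w)$ is a nonzero multiple of a unitary operator implementing $\gamma(w)$.

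Put $\phi_k=\tau^k(\phi)$. For regular $u$, equations \eqref{rec} and \eqref{ybe} give
\[
\phi_0(w)\phi_1(u)\cR_{01}(u-w)\phi_1(w)^{-1}=\phi_1(w)\phi_2(u)\cR_{12}(u-w)\phi_2(w)^{-1}\,\cR_{01}(u).
\]
So the left hand side solves \eqref{rec}. If $R(u-w)$ is invertible, we conclude that
\begin{equation}\label{phiex}
\phi_0(u)\phi_1(w)\ \propto\ \phi_0(w)\phi_1(u)\cR_{01}(u-w)
\end{equation}
with a nonzero scalar factor.

\subsection{The crossing line}

Consider a regular point on the line $\re u=1$. Let $E_{ij}$ be the matrix units at the site $0$. For any operator $O$ write $O=\sum E_{ij}O_{ij}$, where $O_{ij}=\sum_kE_{ki}OE_{jk}$, and put $\tr_0O=\sum O_{ii}$. Introduce the families of vectors
\[
x_{ai}=\phi_{ai}\Omega,\qquad y_{ai}=\psi^\dagger E_{ia}\Omega,
\]
regarded as two vectors $x,y$ in the sum of $d^2$ copies of the GNS space. Since $\psi$ commutes with $\cM_{[1,\infty)}$, for $Z\in\cA_{[1,\infty)}$ we have
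\begin{equation}\label{Fxy}
F[E_{ij}Z]=\omega(\phi E_{ij}Z\psi)=\sum_a\langle y_{aj},\phi_{ai}Z\Omega\rangle .
\end{equation}
In particular, $\langle y,x\rangle=F[1]=1$.

We claim that $\|x\|\,\|y\|\le1$. For families of local operators $A_{ai}$ and $B_{bj}$, equation \eqref{fact} gives
\[
\sum_{a,i}\langle A_{ai}\Omega,x_{ai}\rangle\sum_{b,j}\langle y_{bj},B_{bj}\Omega\rangle=\Lim\sum_{a,i,b,j}\langle A_{ai}\Omega,\ \Gamma_{ai,bj}\,\tau^N(B_{bj})\Omega\rangle,
\]
where $\Gamma_{ai,bj}=\sum_kE_{ka}\tau^N(E_{bj})W_NE_{ik}$. The matrix entries of these operators are
\[
\langle r_0\ldots r_N|\Gamma_{ai,bj}|s_0\ldots s_N\rangle=\delta_{r_0s_0}\delta_{r_Nb}\,\langle i\,a\,r_1\ldots r_{N-1}|M_N^{t_0}|j\,s_1\ldots s_N\rangle .
\]
So the block operator $\Gamma$ is $M_N^{t_0}\otimes1$ up to permutations of the factors, and it is unitary. As $\Omega$ is cyclic, the claim follows.

We are thus in the case of equality of the Cauchy--Schwarz inequality, and $y=x/\|x\|^2$. With the positive operator $Q=\phi^\dagger\phi/\|x\|^2$, equation \eqref{Fxy} becomes
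\begin{equation}\label{FQ}
F[Z]=\omega(\tr_0(QZ)),\qquad Z\in\cA_{[0,\infty)} .
\end{equation}

\subsection{First and second equations}

Now let $\re u=-1$. Assume that $u+2$ and all $v_j$ are regular and that $L(u+2)$ is invertible. Take $Q$ at the point $u+2$, and put $S=C_mL(u+2)$. Define a map on $\End(V^*\otimes V^{\otimes m})$ by
\[
\cE_m\Big(\sum E_{ij}Y_{ij}\Big)=\sum Y_{ij}\,\tau^m(Q_{ij}).
\]
It is positive, because $Q\ge0$ and the operators $\tau^m(Q_{ij})$ commute with the $Y_{kl}$. By \eqref{dual}, the operator $L^*=L^*(u)$ is the adjoint of $L(u+2)^{t_0}$ and is unitary. Therefore
\[
\big(L(u+2)^\dagger E_{ij}L(u+2)\big)_{kl}=\big(L^*E_{kl}L^{*-1}\big)_{ij},
\]
and we obtain
\begin{equation}\label{SQS}
\tr_0\big(S^\dagger\tau^m(Q)S\,XY\big)=\cE_m(L^*X^tL^{*-1}Y).
\end{equation}

This identity is algebraic and holds also for $v=0$. In that case $S^\dagger\tau^m(Q)S=Q$ by \eqref{rec}. Taking $X=Y=1$, we see that $\tr_0Q=\tau^m(\tr_0Q)$ for all $m$. So $\tr_0Q$ commutes with $\cA$ and $U$, and \eqref{FQ} gives $\tr_0Q=1$. Thus $\cE_m$ is unital.

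Let $G$ be a unitary multiple of $\phi_1(v_1)\cdots\phi_m(v_m)$. Applying \eqref{phiex} $m$ times, we find that $\phi_0(u+2)G$ is proportional to $\tau^{-1}(G)\phi_m(u+2)S$. Hence
\[
G^{-1}QG=S^\dagger\tau^m(Q)S,
\]
the scalar factor being fixed by applying $\tr_0$. Introduce the state
\[
\chi[Z]=\omega\big(G\,\cE_m(L^*ZL^{*-1})\,G^{-1}\big).
\]
Since $D(u+2,v)[Z]=F(u+2)[GZG^{-1}]$, equations \eqref{FQ} and \eqref{SQS} give
\begin{equation}\label{chi}
D(u+2,v)[XY]=\chi[X^tL^{*-1}YL^*].
\end{equation}

Now $-\bar u=u+2$, so \eqref{refl} turns \eqref{chi} into $D(u,v)[XY]=\chi[L^{*-1}YL^*X^t]$. By linearity,
\[
D(u,v)[Z]=\chi\big[L^{*-1}(ZL(u)^{-1})^{t_0}\big].
\]
For $Z=XL(u)^{-1}YL(u)$ the right hand side is $\chi[X^tY]$. This is the first equation \eqref{first} with $D^*(u,v)=\chi$, and \eqref{chi} is then the second equation \eqref{second}.

Suppose in addition that $R$ is self-dual. For $v=0$, equation \eqref{SQS} reads
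\[
Q_{kl}=\cE_m\big(\sigma M_m(u+1)\,\sigma^{-1}E_{kl}\sigma\,M_m(u+1)^{-1}\sigma^{-1}\big).
\]
The map $\cE_m$ is a contraction and is the identity on $\cA_{[1,m]}$. By lemma \ref{l:loc}, $M_mXM_m^{-1}$ tends to $\tau\gamma(X)$ as $m\to\infty$. So $Q_{kl}=\tau\gamma(u+1)(\sigma^{-1}E_{kl}\sigma)$. Substituting this into the definition of $\chi$, we get $\chi[Z]=D(v,u+1)[S'\sigma^{-1}Z\sigma S'^{-1}]$ with $S'=C_mL(u+1)$. By \eqref{exch} this means that
\begin{equation}\label{self}
D^*(u,v)[Z]=D(u+1,v)[\sigma_0^{-1}Z\sigma_0].
\end{equation}

\subsection{Full rqKZ equation}\label{ss:full}

So far the equations hold for almost all $u$ with $\re u=-1$, for ergodic $\omega$ and regular $v_j$. The holomorphic functions on a strip with a common bound form a weak$^*$ compact set. The linear relations between boundary values obtained above, and the positivity of $D^*$, are preserved under weak$^*$ limits. So they persist under pointwise limits of $D(\,\cdot\,,v)$ on the imaginary axis.

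This removes the restriction on $v$. It also removes ergodicity. Indeed, the states with $\omega(h)=0$ form a closed face of the set of translation invariant states, and by the Krein--Milman theorem this face is the closed convex hull of its ergodic elements.

Introduce the linear maps
\[
\mathsf A(u)\colon X^tY\mapsto XL(u)^{-1}YL(u),\qquad \mathsf B(u)\colon XY\mapsto X^tL^*(u)^{-1}YL^*(u),
\]
which are meromorphic in $u$. The two equations combine into the full reduced qKZ equation
\begin{equation}\label{full}
D(u+2,v)=D(u,v)\circ\mathsf A(u)\circ\mathsf B(u).
\end{equation}
Use it to define $D$ for $1<\re u<3$. Near a point $u_0$ of the line $\re u=1$, the functions on the two sides are bounded after multiplication by a power of $u-u_0$, and their boundary values agree almost everywhere. By Morera's theorem they form one meromorphic function. It has no pole at $u_0$, being bounded on the left. Iterating and using \eqref{refl}, we arrive at the following result.

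\begin{theorem}\label{t:main}
Let $R$ be admissible, $\omega$ a translation invariant state with $\omega(h)=0$, and $v_1,\ldots,v_m$ imaginary. Then $D(u,v)$ extends to a meromorphic function of $u\in\mathbb C$, which is holomorphic and of norm at most $\dim V$ for $|\re u|\le1$. The functional $D^*$ defined by \eqref{first} is a state for $\re u=-1$, and equations \eqref{second}, \eqref{full} and \eqref{epszero} hold. If $R$ is self-dual, then \eqref{self} holds as well.
\end{theorem}

\section{Ground states}\label{s:G}

\subsection{Crystal limit}

We return to the operator \eqref{norm}. Let $W^0_N(z)$ and $M_N^0(z)$ be built from $R^0(z)$. Define the Hermitian operators
\[
J_{q,N}=\oint_{|z|=1}\frac{dz}{2\pi i}\,W_N^0\,(R^0_{01})^{-1}\partial_zR^0_{01}\,(W_N^0)^{-1}.
\]
By (K3), lemma \ref{l:loc} applies to $R^0(e^u)$ uniformly for $q$ in any interval $[0,q_0]$ with $q_0<1$. So $J_{q,N}$ converges exponentially to some $J_q\in\cA$, and $J_0=H$. The differences $J_{q,N+1}-J_{q,N}$ are exponentially small, while their second $q$-derivatives are $O(N^2)$. By interpolation, their first $q$-derivatives are exponentially small too.

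We have $W_N=(\rho p)^Ng_N^uW_N^0g_0^{-u}$. By lemma \ref{l:loc}, the factors $g$ contribute $O(1)$ to $W_N'W_N^{-1}$. Hence \eqref{eps} and \eqref{nu} show that the mean of $\varepsilon$ over a period is
\begin{equation}\label{mean}
s\,|\log q|\,\big(\nu+\omega(J_q)\big).
\end{equation}
Since $\varepsilon$ is continuous and nonnegative, \eqref{mean} is nonnegative and can vanish only if $\omega(h)=0$. Conversely, by \eqref{epszero} it does vanish if $\omega(h)=0$.

We now show that the Hamiltonian with the density $J_q$ has almost integer spectrum. Let $T(z)=\tr_0M^0_N(z)$ be the transfer operator on the ring with the sites $1,\ldots,N$, and put $N'=\lfloor N/2\rfloor$. We write $\approx$ for equality up to terms exponentially small in $N$, uniformly for $|z|=1$ and $q\le q_0$. For $Z\in\cA_{[0,1]}$, lemma \ref{l:loc} gives
\[
M^0_NZM_N^{0\dagger}\approx\Phi(Z):=\tau\big(W^0_{N'}ZW_{N'}^{0\dagger}\big),
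\]
and $\Phi(Z)$ is trivial at the site $0$. Therefore
\[
\tr_0(M_N^0Z)\,T^\dagger=\sum_{i,j}\big(M_N^0ZE_{ij}M_N^{0\dagger}\big)_{ij}\approx\sum_i\Phi(ZE_{ii})=\Phi(Z).
\]
For $Z=1$ we get $TT^\dagger\approx1$. The derivative $\partial_zT$ is the sum of the cyclic shifts of $\tr_0(M_N^0Z)$ with $Z=(R^0_{01})^{-1}\partial_zR^0_{01}$. Hence, with $\tau$ now the cyclic shift,
\[
\oint_{|z|=1}\frac{dz}{2\pi i}\,\partial_zT\,T^{-1}\approx\mathcal J_N(q):=\sum_{j\in\mathbb Z/N}\tau^j(J_{q,N'}).
\]

The operator $T(z)^\dagger$ is the transfer operator with the auxiliary space $V^*$, so it commutes with all $T(z')$. Thus the $T(z)$ are diagonal in a common orthonormal basis. The integral is Hermitian, and its eigenvalues are winding numbers. It follows that for large $N$ the spectrum of $\mathcal J_N(q)$ lies within $1/4$ of $\mathbb Z$, for all $q\in[0,q_0]$.

We apply the spectral flow of \cite{BMNS}. Consider a $C^1$ path of translation invariant interactions which decay exponentially together with their derivatives, and fix $\delta>0$. The flow is a path of unitaries $U_N(q)$, starting at $1$, which transports the spectral projection of every part of the spectrum that stays at distance at least $\delta$ from the rest. The maps $Z\mapsto U_N^\dagger ZU_N$ converge on local operators to an automorphism $\alpha_q$ of $\cA$ commuting with $\tau$. The construction uses only Lieb--Robinson bounds and is the same on rings, where $U_N$ commutes with the cyclic shift.

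With $\delta=1/2$ we get $\|U_N^\dagger\mathcal J_N(q)U_N-\mathcal J_N(0)\|\le1/4$. Dividing by $N$, we find that
\[
\omega_0(\alpha_q(J_q))=\omega_0(H)
\]
for every translation invariant state $\omega_0$. The minimum of the right hand side is the least mean value $H_{\min}$ of $H$ along a periodic sequence in $\cB$, because the distribution of a pair of neighbours decomposes into cycles. Comparing with \eqref{mean}, we obtain the criterion.

\begin{theorem}\label{t:crystal}
Let $0<q<1$. One has $H_{\min}\ge-\nu$, and the operator \eqref{norm} is saturated if and only if $H_{\min}=-\nu$. In this case its ground states are exactly the states $\omega_0\circ\alpha_q$, where $\omega_0$ runs over the ground states of the classical chain with the energy function $H$.
\end{theorem}

\subsection{Perfect crystals}

Let $\widetilde C(t)=\sum_u\tilde c(u)t^u$ be the inverse of the quantum Cartan matrix, whose entries are $t^{d_i}+t^{-d_i}$ on the diagonal and $[a_{ij}]_t$ off it. Put $b_{ij}=\widetilde C_{ij}(1)$, and define $i^*$ by $\varpi_{i^*}=-w_0\varpi_i$. Suppose that $\ell=nd_i/r$ is an integer and that $V^{(i)}_n$ has two properties.

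\begin{itemize}
\item[(P1)] The crystal $\cB$ is perfect of level $\ell$.
\item[(P2)] The zeros of $p$ are $q^{m_a}$, where $\sum_at^{m_a}=t^{nd_i}[n]_{t^{d_i}}\sum_{u=0}^s\tilde c_{ii}(u)t^u$.
\end{itemize}

Both are known for the following modules; see \cite{FOS,BFKL} for (P1) and \cite{FO,OhS} for (P2).
\begin{equation}\label{list}
\begin{array}{ll}
A_l,\ B_l,\ D_l\colon&\text{all }V^{(i)}_n\text{ with }r\mid nd_i,\\
C_l\colon& V^{(l)}_1,\text{ where }\alpha_l\text{ is the long simple root},\\
E_6,\ E_7,\ E_8,\ F_4,\ G_2\colon& V^{(i)}_1\text{ with }\varpi_i=\theta .
\end{array}
\end{equation}

Let us compute $\nu$. By the quasiperiodicity of $\tilde c$, see \cite{FM}, the sum over $u$ in (P2) equals $\widetilde C_{ii}(t)+t^s\widetilde C_{ii^*}(t)$. The rational functions $\widetilde C(t)$ and $[n]_{t^{d_i}}$ are invariant under $t\mapsto t^{-1}$, so their derivatives vanish at $t=1$. Evaluating (P2) and its derivative at this point, we get
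\[
\deg p=n(b_{ii}+b_{ii^*}),\qquad \sum_am_a=n^2d_i(b_{ii}+b_{ii^*})+nsb_{ii^*}=\kappa+nsb_{ii^*}.
\]
Hence $\nu=nb_{ii}$.

Next we use the path realization \cite{KMN}. Let $\Lambda$ be a dominant affine weight of level $\ell$ and $(\bar b_j)_{j\ge1}$ its ground state path. This path is periodic, and the partial sums of its weights are bounded. Every sequence $(b_j)$ in $\cB$ which agrees with it for large $j$ is an element of the crystal of highest weight $\Lambda$, and has the weight
\[
\Lambda'=\Lambda+\sum_j(\operatorname{wt}b_j-\operatorname{wt}\bar b_j)-\delta\sum_jj\,\big(H(b_{j+1}\otimes b_j)-H(\bar b_{j+1}\otimes\bar b_j)\big),
\]
where $\delta$ is the null root. Take $b_j=v_+$ for $j\le N$ and $b_j=\bar b_j$ for $j>N$. If $\bar H$ is the mean of $H$ along $(\bar b_j)$, then
\[
(\Lambda'|\Lambda')=N^2\big((\mu|\mu)+r\ell\bar H\big)+O(N).
\]
Every weight of an integrable highest weight module satisfies $(\Lambda'|\Lambda')\le(\Lambda|\Lambda)$ \cite[Proposition 11.4]{Kac}. Therefore
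\[
H_{\min}\le\bar H\le-\frac{(\mu|\mu)}{r\ell}=-nb_{ii}=-\nu .
\]
By theorem \ref{t:crystal}, $R$ is saturated for all $0<q<1$.

\subsection{Massless chains}

Saturation survives the limit $q\to1$. The maximum principle, applied inside and outside the unit circle, gives
\[
\|p(z)R^0(z)\|\le\max\big(|p(z)|,\,|z^{\deg p}p(1/z)|\big).
\]
So the functions $p(q^{su})R^0(q^{su})/p(1)$ are locally bounded as $q\to1$, and their limit points are polynomials in $u$. These are the rational $R$-matrices of the isotropic chains, for example $P-(l+1)u/2$ for the vector representation of $\mathfrak{sl}_{l+1}$.

The boundary values of $\log|\rho(u)p(1)|$ are, up to terms tending to zero, finite sums of functions $-\log|(q^{su}-q^m)/(1-q^{m'})|$ without singularities on the line in question. They converge locally uniformly and are $O(\log(2+|u|))$ uniformly in $q$. So their Poisson integrals converge, and by reflection $\rho(u)p(1)$ converges near every point of $\Sigma$. Thus, along a subsequence, \eqref{norm} tends to an admissible operator, to which we refer as the case $q=1$. The densities $h$ converge too. Since the minimum of $\omega(h)$ is continuous in $h$, the limit is saturated.

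The critical XXZ chain is also covered. For $0<\vartheta<\pi$, take the six-vertex weights $\sin\vartheta(1-u)$, $\sin\vartheta u$, $\sin\vartheta$, and multiply them by
\[
\frac1{\sin\vartheta(1-u)}\exp\Big(-\int_0^\infty\frac{\sinh(2\vartheta ux)\,\sinh((\pi-\vartheta)x)}{x\,\sinh(\pi x)\cosh(\vartheta x)}\,dx\Big).
\]
This standard factor is invariant under $u\mapsto1-u$ and makes the $R$-operator admissible. The equality $\min\omega(h)=0$ is the formula of Yang and Yang for the ground state energy \cite{YY,Koz}.

\begin{theorem}\label{t:list}
Consider the chain of a module satisfying \textup{(P1)} and \textup{(P2)}, in particular of any module in \eqref{list}, with $0<q\le1$, or the critical XXZ chain. The conclusions of theorem \ref{t:main} hold for every ground state, and hence for every zero temperature limit point of the inhomogeneous density operators.
\end{theorem}

\subsection{Uniqueness}\label{ss:unique}

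For the vector representation of $\mathfrak{sl}_{l+1}$ we have $\cB=\{1,\ldots,l+1\}$. With a suitable numbering, $H(a\otimes b)$ is $-1$ for $a<b$ and $0$ otherwise. Among any $l+1$ consecutive bonds at least one has $H=0$, and in a ground state exactly one does. So a classical ground state is supported on the $l+1$ shifts of the periodic sequence with period $1,2,\ldots,l+1$. These differ at every site, so the local density matrices are diagonal, and translation invariance fixes the weights. By theorem \ref{t:crystal}, the ground state is unique for every $0<q<1$.

Now let $d=2$ and $R(u)\propto P-u$. This operator is self-dual, with $\sigma^{-1}X^t\sigma=\tr X-X$. Let $f(u)$ be the difference of the functionals $D(u,v_1,\ldots,v_m)$ of two ground states. It is holomorphic and bounded for $|\re u|\le1$, and by \eqref{first} and \eqref{self}
\begin{equation}\label{xxx}
f(u+1)[(\tr X-X)Y]=f(u)[XL(u)^{-1}YL(u)].
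\end{equation}
We prove that $f=0$ by induction on $m$. For $m=0$ the function $f$ has period $2$, so it is constant. Then \eqref{xxx} gives $2f[X]=f[1]\tr X=0$.

Let $m\ge1$. By continuity we may take the $v_j$ distinct. We have $L(v_1)=P_{01}L'$, where $L'=R_{1m}(v_1-v_m)\cdots R_{12}(v_1-v_2)$. Thus
\[
XL(v_1)^{-1}YL(v_1)=L'^{-1}(XP_{01}YP_{01})L',
\]
and the operator in parentheses is trivial at the site $1$. By \eqref{exch}, conjugation by $L'$ moves this site to the last place, where it can be dropped. So at $u=v_1$ the right hand side of \eqref{xxx} involves only $m$ sites, and $f(v_1+1)=0$ by induction. Permuting the $v_j$ by means of \eqref{exch}, we get $f(v_j+1)=0$ for all $j$.

Write \eqref{xxx} as $f(u+1)=\mathsf C(u)f(u)$. The rational function $\mathsf C$ has only simple poles, at the points $v_j\pm1$. Those with $\re u\ge0$ are cancelled by the zeros of $f$. Hence $f$ is holomorphic in the right half-plane, and by \eqref{refl} it is entire. With respect to the Hilbert--Schmidt norm, $\|\mathsf C(u)\|\le1+O(1/|u|)$, so $f$ grows at most polynomially. Being bounded on the imaginary axis, it is constant, and it vanishes at $v_1+1$. Together with section \ref{ss:zero}, this proves the following.

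\begin{theorem}\label{t:unique}
The spin $1/2$ Heisenberg antiferromagnet has exactly one translation invariant ground state. The same holds for the chain of the vector representation of $\mathfrak{sl}_{l+1}$ for every $l\ge1$ and $0<q<1$. In these cases the inhomogeneous density operators converge as $\beta\to\infty$, and their limits satisfy the reduced qKZ equation.
\end{theorem}

\subsection{A module which is not saturated}

Let $V$ be the vector representation of $\mathfrak{sp}_{2l}$, $l\ge2$, so that $s=2l+2$ and $\kappa=2$. On the components of $V\otimes V$ with highest weights $2\varpi_1$, $\varpi_2$ and $0$, the eigenvalues of $\cR^0(z)$ are
\[
1,\qquad \frac{1-q^2z}{z-q^2},\qquad \frac{1-q^sz}{z-q^s}.
\]
So $p(z)=(z-q^2)(z-q^s)$ and $\nu=1$. The function $H$ is $0$ on the component $2\varpi_1$, which consists of the weakly ordered pairs of the $2l$ letters, and is $-1$ elsewhere. Hence $H_{\min}=-1+1/(2l)$, and $R$ is not saturated.

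The operator $R$ is self-dual. The scalar factor relating $R^*(u-1)$ to $\sigma_1R(u)\sigma_1^{-1}$ is constant. Indeed, both operators are holomorphic and nowhere zero on $\Sigma$, and the modulus of the factor is periodic and equal to $1$ on the boundary.

Suppose that for some translation invariant state $D(u,0)$ is holomorphic for $|\re u|\le1$ and satisfies \eqref{first} and \eqref{self}. Equation \eqref{first} can be written as $D^*[Z]=D[(R^*Z)^{t_0}R]$. For $Z=R^{*-1}\partial_uR^*$ it gives
\[
\varepsilon(u+1)=-\varepsilon(u),\qquad -1\le\re u\le0 .
\]
The left hand side can have poles only where $\re u$ is $-l/(l+1)$ or $0$. The right hand side can have poles only where $\re u$ is $-1/(l+1)$ or $-1$. So there are no poles, and $\varepsilon$ extends to an entire function. It is antiperiodic in the real direction and periodic in the imaginary one, so it vanishes. Then $\omega(h)=\varepsilon(0)=0$, which is impossible.

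\begin{theorem}\label{t:sp}
For the vector representation of $\mathfrak{sp}_{2l}$, $l\ge2$, and $0<q<1$, there is no translation invariant state whose two-site density operator $D(u,0)$ is holomorphic for $|\re u|\le1$ and satisfies \eqref{first} and \eqref{self}.
\end{theorem}

\section{Conclusions}

The reduced qKZ equation, together with the analyticity that gives it a meaning, follows from the equality case of the bound \eqref{lower}. For $0<q<1$ the question of equality is decided in the crystal limit. This proves the equation for chains associated with every simple Lie algebra, and shows that the statement cannot be extended to all modules.

Several questions remain open. We have not treated the disorder parameters of \cite{KNR}, nor ground states which are not translation invariant. Outside the cases of theorem \ref{t:unique}, we prove the equation for every zero temperature limit point but do not show that there is only one. Theorem \ref{t:sp} does not exclude a continuation with poles inside the strip. The list \eqref{list} reflects the results on (P1) and (P2) that we quote, and we expect a Kirillov--Reshetikhin module to be saturated exactly when $r$ divides $nd_i$.

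\appendix

\section{Proof of the locality lemma}

Write $W=W_N(u)$ and $h_j=\tau^{j-1}(h)$. Let $W^{(j)}$ be obtained from $W$ by differentiating the factor $\cR_{j-1,j}$. Replace $u$ by $u+v$ in \eqref{ybe} and differentiate at $v=0$. This gives
\[
W^{(j)}-W^{(j+1)}=Wh_{j+1}-h_jW,\qquad 1\le j<N .
\]
Summing by parts, we obtain
\[
W'=NW^{(N)}+\sum_{j<N}j\,(W^{(j)}-W^{(j+1)})=-\sum_{j=1}^N\mathcal K_j\,W+W\sum_{j<N}j\,h_{j+1},
\]
where $\mathcal K_j=jh_j$ for $j<N$ and $\mathcal K_N=-N\cR'_{N-1,N}\cR_{N-1,N}^{-1}$. For $u=it$ with $|t|\le T$, the operator $\mathcal K_j$ is Hermitian, acts at the sites $j-1,j$, and has norm at most $cj$. Here $c>0$ is a bound for $\|R'\|$.

Let $X$ act at the site $0$ and have norm $1$. It commutes with all $h_{j+1}$, so $X(t)=W_N(it)XW_N(it)^{-1}$ solves
\begin{equation}\label{ode}
\dot Z=-i\sum_j[\mathcal K_j,Z].
\end{equation}
For any solution $Z$, let $\delta_j(t)$ be the distance from $Z(t)$ to $\cA_{[0,j-1]}$. The flow with $\mathcal K_j$ omitted preserves this distance, and $\mathcal K_j$ commutes with $\cA_{[0,j-2]}$. By Duhamel's formula,
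\[
\delta_j(t)\le\delta_j(t_0)+2cj\,\Big|\int_{t_0}^t\delta_{j-1}(t')\,dt'\Big| .
\]
Suppose that $Z(t_0)\in\cA_{[0,m-1]}$, $2m\le N$ and $|t-t_0|\le1/(16c)$. Iterating from $j=2m$ down to $j=m+1$, we get
\[
\delta_{2m}(t)\le\binom{2m}{m}(2c|t-t_0|)^m\|Z\|\le2^{-m}\|Z\| .
\]

Apply this to the solution whose value at $t_0$ is a best approximation of $X(t_0)$ in $\cA_{[0,m-1]}$. Its norm is at most $2$, so the distances of $X(t)$ satisfy
\[
\delta_{2m}(t)\le\delta_m(t_0)+2^{1-m}.
\]
Starting from $t_0=0$ and making $k=\lceil16cT\rceil$ steps, we find $\delta_{2^km}(t)\le2^{2-m}$ whenever $2^km\le N$. Thus $\delta_N(t)$ is exponentially small in $N$.

The passage from $N$ to $N+1$ conjugates $X(t)$ by the unitary $\cR_{N,N+1}$, which commutes with $\cA_{[0,N-1]}$. It changes $X(t)$ by at most $2\delta_N(t)$. This proves the lemma for operators at the site $0$.

Finally, let $Z$ be local and supported at sites $\le m$, where $m\ge0$. Write $W_N=\tau^m(W_{N-m})W_m$ and $W_mZW_m^{-1}=\sum Z_{ij}\tau^m(E_{ij})$. The operators $Z_{ij}$ are supported at sites $<m$ and commute with $\tau^m(W_{N-m})$. So the general case follows from the case of one site.

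\end{document}
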